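\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The range of weighted Strichartz and smoothing estimates]
{The range of Strichartz and smoothing estimates with Morrey-Campanato weights in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barcel\'o, Bennett, Carbery, Ruiz and Vilela asked for which $s$ and $p$ the estimate
$$\|e^{it\Delta}f\|_{L^2_{x,t}(w(x,t))}\leq C\|w\|_{\LL_2^{2s+2,p}}^{1/2}\|f\|_{\dot H^s}$$
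holds. In dimensions $n\geq5$ we determine the range, apart from its border line, for every $p\geq(n+4)/4$. For all smaller $p$ we locate the critical regularity to within $2/n$. For time-independent weights we prove the smoothing estimate with an arbitrarily small loss of derivatives when $p\geq(n+4)/4$. Here the classical exponent is $(n-1)/2$, and no exponent below $n/4$ is possible. The proof follows a random wave packet through all scales and reduces the estimates to Mann's theorem on sums of sets of integers. We apply the results to global well-posedness with singular potentials.
\end{abstract}

\maketitle

\section{Introduction}

A weighted $L^2$ estimate for the free Schr\"odinger flow tells us which potentials can be treated as perturbations. The Morrey-Campanato classes are the usual setting for such estimates when the potential is too singular for the critical Lebesgue space. We write
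\begin{align*}
\|w\|_{\LL^{\alpha,p}}&=\sup_{x,r}r^\alpha\bigg(\frac1{r^n}\int_{Q(x,r)}w(y)^pdy\bigg)^{1/p},\\
\|w\|_{\LL_2^{\alpha,p}}&=\sup_{x,t,r}r^\alpha\bigg(\frac1{r^{n+2}}\int_{Q(x,r)\times I(t,r^2)}w(y,t')^pdydt'\bigg)^{1/p}
\end{align*}
for weights $w\geq0$ on $\R^n$ and on $\R^{n+1}$, respectively. The cube $Q(x,r)$ has center $x$ and side $r$, and the interval $I(t,r^2)$ has center $t$ and length $r^2$.

These classes grow as $p$ decreases. In the estimates below $\alpha$ is fixed by scaling, so the problem is how small $p$ can be. The known sufficient conditions come from the decay of the Schr\"odinger kernel. In high dimensions and at low regularity they differ from the necessary conditions by a factor of about two in $p$. The purpose of this paper is to remove that factor. Throughout we put
$$p_n=\frac{n+4}4.$$

\subsection{Strichartz and smoothing estimates}
We begin with time-dependent weights and the estimate
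\begin{equation}\label{dep}
\|e^{it\Delta}f\|_{L^2_{x,t}(w(x,t))}\leq C\|w\|_{\LL_2^{2s+2,p}}^{1/2}\|f\|_{\dot H^s},\qquad 1<p\leq\frac{n+2}{2s+2}.
\end{equation}
Barcel\'o et al.\ \cite{BBCRV2} proved \eqref{dep} for $s\geq\frac n4$, showed that it fails for $0\leq s<\frac{n+4}{4p}-1$, and asked what happens in between. Koh and Seo \cite{KoS} proved it for $s>\frac{n+2}{4p}-\frac12$ and showed that it fails for
\begin{equation}\label{nec}
s<\min\Big\{\frac1{2p},\ \frac{n+2}{4p}-\frac12\Big\}.
\end{equation}
Their results settle the range $p\geq n/2$ up to the border line, and they conjectured that their sufficient condition is optimal for all $p$. We show that the necessary conditions are the ones that give the correct picture.

\begin{thm}\label{thm1}
Let $n\geq5$. Then \eqref{dep} holds if
$$s>\max\Big\{\frac1{2p},\ \frac{n+4}{4p}-1+\frac2n\Big(1-\frac1p\Big)\Big\}.$$
\end{thm}

\begin{rem}
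The maximum equals $\frac1{2p}$ exactly when $p\geq p_n$. Together with \cite{KoS}, the theorem therefore shows that the right side of \eqref{nec} is the critical regularity for every $p\geq p_n$. At $p=p_n$, for example, it is $\frac2{n+4}$, while the previous sufficient condition was $s>\frac n{2(n+4)}$.
\end{rem}

\begin{rem}
For $p<p_n$ the theorem misses the necessary conditions by less than $2/n$ derivatives, and we do not close this gap. What remains open for $n\geq5$, besides border lines, is the thin triangle in the $(s,1/p)$-plane with vertices $(\frac n4,1)$, $(\frac2{n+2},\frac4{n+2})$ and $(\frac2{n+4},\frac4{n+4})$. Our method gives nothing beyond \cite{KoS} when $n\leq4$.
\end{rem}

For time-independent weights the corresponding estimate is
\begin{equation}\label{indep}
\|e^{it\Delta}f\|_{L^2_{x,t}(w(x))}\leq C\|w\|_{\LL^{2s+2,p}}^{1/2}\|f\|_{\dot H^s},\qquad 1<p\leq\frac n{2s+2}.
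\end{equation}
When $s=0$ this is the smoothing estimate for the Fefferman-Phong class. It holds for $p>\frac{n-1}2$ by the work of Chanillo and Sawyer \cite{CS}, Chiarenza and Ruiz \cite{CR}, and Ruiz and Vega \cite{RV}. For $s>0$ it was obtained in \cite{BBCRV} when $p>\frac{n-1}{2(2s+1)}$.

\begin{thm}\label{thm2}
Let $n\geq5$. Then \eqref{indep} holds if
$$s>\max\Big\{0,\ \frac{n+2}{4p}-1+\frac2n\Big(1-\frac1p\Big)\Big\}.$$
In particular, it holds for all $s>0$ when $p\geq p_n$.
\end{thm}

The familiar example built from lattice points on spheres (see, for example, \cite{IR}) gives the following.

\begin{prop}\label{prop0}
Let $n\geq5$ and $s\geq0$. Estimate \eqref{indep} is false if $p<\frac n{4(s+1)}$.
\end{prop}

\begin{rem}
Thus the threshold in $p$ for smoothing with an arbitrarily small loss of derivatives lies between $\frac n4$ and $\frac n4+1$. We do not obtain the endpoint $s=0$.
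\end{rem}

Both theorems come from a single local estimate.

\begin{thm}\label{thm3}
Let $n\geq2$ and $R\geq1$. Let $X\subset\R^{n+1}$ be a union of unit lattice cubes contained in a cube of side $R$. Assume that $|X\cap Q|\leq\gamma r^{n/2-1}$ for every cube $Q$ of side $r\geq1$. If $\widehat f$ is supported in $\{|\xi|\leq4\}$, then for every $\ep>0$
$$\int_X|e^{it\Delta}f|^2dxdt\leq C_\ep R^\ep\gamma^{1/p_n}\|f\|_2^2.$$
\end{thm}

Under this hypothesis the decay of the kernel gives the bound $\gamma$. The fractal $L^2$ estimate of Du and Zhang \cite{DZ} gives $\gamma^{\frac2{n+1}}R^{\frac{n-2}{2(n+1)}+\ep}$; see \cite{CIW,Ki} for related estimates based on decoupling. For Morrey-Campanato weights one needs a small power of $\gamma$ with no power of $R$. When $n\geq4$, a single wave packet shows that the power $1/p_n$ cannot be lowered.

\subsection{Applications}
Consider the Cauchy problem
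\begin{equation}\label{cp}
\begin{cases}
i\partial_tu+\Delta u+V(x,t)u=F(x,t),\\
u(x,0)=f(x).
\end{cases}
\end{equation}
The weighted theory of \cite{RV} treats potentials dominated by a small weight in $\LL^{2,p}$ with $p>\frac{n-1}2$. For localized potentials whose singularities are slightly weaker than critical, we can lower the exponent to $p_n$.

\begin{thm}\label{thm4}
Let $n\geq5$, $0<\alpha<2$ and $p_n<p\leq n/\alpha$. Assume that $|V(x,t)|\leq w(x)$, where $w$ is supported in the unit ball and $\|w\|_{\LL^{\alpha,p}}$ is small enough. If $f\in L^2$ and $F\in L^2_{x,t}(w^{-1})$, then \eqref{cp} has a unique solution in $C_tL^2_x\cap L^2_{x,t}(w)$, and
$$\sup_{t\in\R}\|u\|_{L^2_x}+\|u\|_{L^2_{x,t}(w)}\leq C\|f\|_2+C\|F\|_{L^2_{x,t}(w^{-1})}.$$
\end{thm}

\subsection{Main ideas}
We outline the proof of Theorem \ref{thm3}. Scales are measured by their logarithms to a large fixed base $K$.

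\smallskip

\noindent\textit{A random wave packet.}
We choose a random point of $X$ and then, scale by scale, a random wave packet through it. At the angular scale $K^{-l}$ the directions are grouped near a plane of some dimension $k_l$, as in the broad-narrow method of Bourgain and Guth \cite{BG}. The wave is then locally constant in the other $n-k_l$ directions. So either $X$ has dimension $d_l\geq n-k_l$ at the spatial scale $K^l$, or mass is lost. The integral over $X$ can be large only if there is a large set $\cC$ of scales $\tau$ at which the packet meets $X$ at several times about $K^\tau$ apart.

\smallskip

\noindent\textit{Reflection of scales.}
A digit of the direction has bounded entropy, so it is almost independent of all but a few digits of the position. The same holds for a digit of the time and the digits of the trajectory. These two facts force the position at scale $K^l$ to be almost invariant along the plane of directions at scale $K^{-\phi}$, for most pairs with $\phi+l\in\cC$. This conclusion is of the same type as in Hochman's inverse theorem \cite{H}, although we derive it directly. It gives $d_\phi+d_l\geq n$. When the planes at the two scales are close, it gives $d_l=n$.

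\smallskip

\noindent\textit{Sums of sets of scales.}
Roth's theorem shows that the second case occurs for most $l\in\cC/2$. Mann's theorem then produces one scale at which $X$ is too large. The use of branching scales to study discretized sum-product problems goes back to Bourgain \cite{B}; see also Orponen \cite{O}. We use neither a sum-product theorem nor decoupling.

\medskip

Section \ref{sec2} collects the facts about entropy and sumsets that we need. In Section \ref{sec3} we deduce Theorems \ref{thm1} and \ref{thm2} from Theorem \ref{thm3}, which is proved in Sections \ref{sec4} and \ref{sec5}. Theorem \ref{thm4} and Proposition \ref{prop0} are proved in Sections \ref{sec6} and \ref{sec7}. We write $A\lesssim B$ for $A\leq CB$. In Sections \ref{sec2}, \ref{sec4} and \ref{sec5} such constants depend only on $n$.

\section{Preliminaries}\label{sec2}

\subsection{Information}
Let $K$ be a large integer, and let $\log$ denote the logarithm to base $K$. For random variables $Y,Z$ with finitely many values, the conditional information is the random variable
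$$\iota(Y|Z)(\omega)=-\log\mathbb P\big(Y=Y(\omega)\,\big|\,Z=Z(\omega)\big).$$
Its mean is the entropy $H(Y|Z)$, and $I(Y;Y'|Z)=H(Y|Z)-H(Y|Y',Z)$. The chain rule $\iota(Y,Y'|Z)=\iota(Y'|Z)+\iota(Y|Y',Z)$ holds pointwise. Hence $\iota(Y|Z)-\iota(Y|Y',Z)$ is symmetric in $Y$ and $Y'$.

\begin{lem}\label{info}
We have $\E\big(\iota(Y|Y',Z)-\iota(Y|Z)\big)_+\leq1/\ln K$, and therefore
$$\E\big|\iota(Y|Y',Z)-\iota(Y|Z)\big|\leq I(Y;Y'|Z)+2/\ln K.$$
If $Y$ has at most $K^{a(Z)}$ values once $Z$ is known, then $\E(\iota(Y|Z)-a(Z))_+\leq1/\ln K$.
\end{lem}

\begin{proof}
In both cases the variable $W$ inside the positive part satisfies $\E K^W\leq1$. Thus $\mathbb P(W>r)\leq K^{-r}$.
\end{proof}

We say that $Z$ \emph{almost determines} $Z'$ if it leaves only $K^{o(1)}$ possibilities for $Z'$ as $K\to\infty$. Adding such a $Z'$ to the condition changes $\iota(Y|Z)$ by $o(1)$ in $L^1$. So does replacing $Y$ by $Y'$, if these almost determine each other when $Z$ is known. We use these consequences of the lemma without further comment.

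\subsection{Sums of sets of scales}
We recall three known theorems. The first is Mann's theorem \cite{M} in the finite form given in \cite{D}. The second is Green's removal lemma \cite{G}. The third is Roth's theorem in the form due to Varnavides \cite{V}.

\begin{lem}\label{known}
\textup{(a)} Let $A,B$ be sets of nonnegative integers containing $0$, and let $0<\beta\leq1$. If $\#(A\cap[1,r])+\#(B\cap[1,r])\geq\beta r$ for $r=1,\dots,N$, then $\#((A+B)\cap[1,N])\geq\beta N$.

\textup{(b)} For each $\ep>0$ there is $\delta>0$ with this property. If $A_1,A_2,A_3\subset\Z\cap[0,N]$ and $a_1+a_2=a_3$ has at most $\delta N^2$ solutions with $a_i\in A_i$, then all solutions can be destroyed by deleting at most $\ep N$ elements from each set.

\textup{(c)} For each $\ep>0$ there is $\delta>0$ such that, for large $N$, any set of at least $\ep N$ integers in $[0,N]$ contains more than $\delta N^2$ nontrivial three-term progressions.
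\end{lem}

Part (a) has a continuous form. Let $A,B\subset(0,\infty)$ be finite unions of open intervals with $|A\cap[0,r]|\geq\nu r$ and $|B\cap[0,r]|\geq ar$ for $r\leq\ell$, where $\nu,a>0$. Then
\begin{equation}\label{mann}
|(A+B)\cap[0,\ell]|\geq\min\{1,\nu+a\}\ell.
\end{equation}
To see this, apply (a) to $\{i\geq0:\dist(i/q,A)\leq1/q\}$ and the analogous set for $B$, and let $q\to\infty$.

\begin{lem}\label{cont}
Let $\cC\subset(0,\infty)$ be a nonempty finite union of bounded open intervals, and let $S=\sup\cC$. Let $\zeta:[0,S]\to[-1,1]$ be a step function. Assume that, away from the jumps of $\zeta$,
$$\zeta(r)+\zeta(r')\geq0\quad\text{if }r+r'\in\cC,\qquad \zeta(r)=1\quad\text{if }2r\in\cC.$$
Then $\int_0^r\zeta\geq|\cC|/2$ for some $r\in[S/2,S]$.
\end{lem}

\begin{proof}
Put $e(r)=|\cC\cap[0,r]|$ and $W(r)=\int_0^r\zeta-\frac12e(2r)$. Suppose that $W<0$ on $[S/2,S]$, and let $r_0<S/2$ be the last zero of $W$. Replace $\zeta$ by $\zeta(\cdot+r_0)$ and $\cC$ by $(\cC-2r_0)\cap(0,\infty)$. The hypotheses are preserved, so we may assume that $W<0$ on $(0,S]$. Since $W'=0$ on $\cC/2$, it follows that $\inf\cC>0$ and that $\zeta<0$ near $0$.

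Let $a$ be the maximum of $e(r)/r$, attained at $\tau\in(0,S]$. Then $D=(\tau-\cC)\cap(0,\tau)$ satisfies $|D\cap[0,r]|\geq ar$ for $r\leq\tau$. For $0<h<1$, let $N$ and $M$ be the sets of continuity points in $(0,\tau)$ at which $\zeta<-h$ and $\zeta\leq h$, respectively. We claim that
\begin{equation}\label{NM}
|N|+|M|\leq\tau-\tfrac12e(2\tau).
\end{equation}
Since $\int_0^\tau\zeta=\int_0^1(\tau-|N|-|M|)dh$, this gives $W(\tau)\geq0$, a contradiction.

The set $M$ is disjoint from $\cC/2$, which proves \eqref{NM} if $N$ is empty. Otherwise let $b=\inf N$. The greatest convex minorant of $r\mapsto|N\cap[b,r]|$ on $[b,\tau]$ has vertices $b=b_0<\dots<b_q=\tau$ and slopes $0<\nu_1<\dots<\nu_q$. We apply \eqref{mann} to $(N-b_{i-1})\cap(0,\infty)$ and $D$, and get
$$|(N+D)\cap[b_{i-1},b_i]|\geq\min\{1,\nu_i+a\}(b_i-b_{i-1}).$$
Now $N+M$ misses $\cC$, so $N+D$ misses $\tau-M$. The set $\tau-M$ contains an interval ending at $\tau$, because $\zeta<0$ near $0$. Hence $\nu_q+a<1$, and so $\nu_i+a<1$ for all $i$. Summing over $i$ gives
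$$|N|+a(\tau-b)\leq\tau-b-|M\cap[0,\tau-b]|.$$
On the other hand,
$$|M\cap[\tau-b,\tau]|\leq b-\tfrac12\big(e(2\tau)-e(2\tau-2b)\big)\leq b-\tfrac12e(2\tau)+a(\tau-b).$$
The sum of these two inequalities is \eqref{NM}.
\end{proof}

We need a discrete version that allows exceptions. Given $\cA\subset\Z\cap[0,J/2)$, call a pair of integers $0\leq\phi<l<J$ \emph{linked} if $|\phi+l-2\sigma-4|\leq1$ for some $\sigma\in\cA$.

\begin{lem}\label{disc}
Given $\ep>0$ and a finite set of colors, there is $\delta>0$ such that the following holds for large $J$. Let each integer $0\leq l<J$ carry a color, an integer $0\leq k_l\leq n$ and a number $d_l\geq0$. Assume that
\begin{itemize}
\item[(i)] $d_l\geq n-k_l-\ep$ for all but $\delta J$ values of $l$;
\item[(ii)] for all but $\delta J^2$ linked pairs, $d_l\geq k_\phi-\ep$, and $d_l\geq n-\ep$ if $\phi$ and $l$ have the same color.
\end{itemize}
Then there is an integer $l_0\leq J$ such that $\#(\cA\cap[l_0,J))\leq\ep J$ and
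$$\sum_{l<l_0}d_l\geq\frac n2(l_0+\#\cA)-C\ep J.$$
\end{lem}

\begin{proof}
Put $e_l=\min\{n,\lfloor d_l+\ep\rfloor\}$. Consider the $l\in\cA+2$ of one color for which $e_l<n$. The endpoints of any three-term progression among them form an exceptional pair in (ii). By Lemma \ref{known}(c), if $\delta$ is small we can delete $\ep J/3$ elements from $\cA$ and have $e_l=n$ on $\cA+2$.

By (i) and (ii), there are $O(\delta J^2+J)$ ordered pairs with $e_\phi+e_l<n$ and $\phi+l\in2\cA+\{3,4,5\}$. We apply Lemma \ref{known}(b) to the sets $\{e\leq i\}$, $\{e<n-i\}$ and $2\cA+c$, for $0\leq i<n$ and $c=3,4,5$. We reset $e_l=n$ at the elements deleted from the first two sets. From $\cA$ we remove the elements that correspond to deletions from the third set, and also those with $2\sigma+6>J$. In total, at most $\ep J$ values of $e$ change and at most $\ep J$ elements leave $\cA$.

If nothing is left of $\cA$, take $l_0=0$. Otherwise apply Lemma \ref{cont} with $\cC=\bigcup_\sigma(2\sigma+4,2\sigma+6)$, the union being over the remaining $\sigma$, and with $\zeta(r)=2e_{\lfloor r\rfloor}/n-1$. Rounding the resulting $r$ upward gives $l_0$.
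\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec3}

In this section we take Theorem \ref{thm3} for granted. For a weight on $\R^{n+1}$ put
$$[w]_{a,p}=\sup_Qr^a\bigg(\frac1{r^{n+1}}\int_Qw^p\bigg)^{1/p},$$
where $Q\subset\R^{n+1}$ runs over cubes of side $r\geq1$. Let $P_0$ be a Littlewood-Paley projection to $1/2\leq|\xi|\leq2$.

\begin{prop}\label{freq}
Let $n\geq5$, $p>1$ and $a>\max\{2,\frac{n+2}{2p}+\frac4n(1-\frac1p)\}$. Then
$$\|e^{it\Delta}P_0f\|_{L^2(w)}\leq C[w]_{a,p}^{1/2}\|f\|_2.$$
\end{prop}

\begin{proof}
The two terms in the maximum agree at $p=p_n$. By H\"older's inequality we may therefore assume that $p<p_n$. Write $p=1-\theta+\theta p_n$ with $\theta=4(p-1)/n\in(0,1)$. The condition on $a$ says that $n+1-ap<n/2-\theta$. Normalize $[w]_{a,p}=1$.

For dyadic $\lambda\leq1$, let $X_\lambda$ be the union of the unit lattice cubes on which the integral of $w$ lies in $(\lambda/2,\lambda]$. By the Sobolev inequality on these cubes, it suffices to show that
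\begin{equation}\label{level}
\int_{X_\lambda}|e^{it\Delta}P_0f|^2dxdt\lesssim\lambda^{\nu-1}\|f\|_2^2
\end{equation}
for some $\nu>0$, since derivatives are harmless at frequency one. A cube $Q$ of side $r\geq1$ satisfies $|X_\lambda\cap Q|\lesssim\min\{\lambda^{-p}r^{n+1-ap},r^{n+1}\}$. Taking a geometric mean, we find small $\nu,\kappa>0$ such that
$$|X_\lambda\cap Q|\lesssim\Gamma r^{n/2-\theta-\kappa},\qquad\Gamma=\lambda^{-p(1-\nu)}.$$

We use the $TT^*$ argument. The space-time kernel of $e^{it\Delta}P_0^2$ is $O((1+|(x,t)|)^{-n/2})$. Split it smoothly into pieces on which $1+|(x,t)|\sim R$, with $R$ dyadic, and let $N_R$ be the norm of such a piece on $L^2(X_\lambda)$. Schur's test gives $N_R\lesssim\Gamma R^{-\theta-\kappa}$.

For a second bound we localize to cubes of side $CR$ and write the cutoff as an integrable superposition of modulations. Theorem \ref{thm3} then gives $N_R^{p_n}\lesssim R^\ep\Gamma R^{1-\theta}$. Hence
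$$N_R^p=N_R^{1-\theta}N_R^{\theta p_n}\lesssim\Gamma R^{\ep-\kappa(1-\theta)}.$$
For small $\ep$ we can sum $N_R$ over $R$, and \eqref{level} follows.
\end{proof}

A cube of side $r\geq1$ is contained in a parabolic box of width $r$. Therefore $[w]_{\alpha-1/p,p}\leq\|w\|_{\LL_2^{\alpha,p}}$. For time-independent weights, $[w]_{\alpha,p}\leq\|w\|_{\LL^{\alpha,p}}$. With $\alpha=2s+2$, the proposition gives Theorems \ref{thm1} and \ref{thm2} for $P_0f$. By scaling it gives them for each dyadic frequency.

The frequencies are summed as in \cite[Section 3]{KoS}. Let $1<q<p$ and $w_*=(\mathcal Mw^q)^{1/q}$, where $\mathcal M$ is the maximal function in $x$. Then $w\leq w_*$, and $w_*(\cdot,t)$ is an $A_2$ weight with a uniform constant. Moreover, the norm of $w_*$ is at most a constant times that of $w$. This holds in $\LL^{\alpha,p}$ (see \cite{CS}), and in $\LL_2^{\alpha,p}$ when $\alpha>2/p$ (see \cite[Lemma 2.3]{KoS}). The Littlewood-Paley theorem in $L^2(w_*)$ now completes the proof of both theorems.

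\section{Proof of Theorem \ref{thm3}}\label{sec4}

After a fixed linear change of variables, we may consider $u=e^{it\Delta/2}f$ with $\widehat f$ supported in $[0,1)^n$ and $\|f\|_2=1$. We identify $X$ with the set of lower corners of its cubes, and assume that $\emptyset\neq X\subset\Z^{n+1}\cap[0,K^J)^{n+1}$.

Fix $\ep>0$. We choose a large integer $m$ depending on $\ep$ and $n$. Then we choose integers $K,L,J$ in this order, each much larger than the one before, with $J$ a multiple of $m$. The symbol $o(1)$ denotes a quantity that tends to zero when $J\to\infty$, then $L\to\infty$, and then $K\to\infty$. It suffices to prove that
\begin{equation}\label{goal}
\log\int_{X+[0,1]^{n+1}}|u|^2\leq\frac{\log\gamma}{p_n}+(C\ep+o(1))J.
\end{equation}
For families of random variables indexed by a scale or a pair of scales, $Y\preceq Y'$ means that the average of $\E(Y-Y')_+$ over the indices is $o(1)$. We write $Y\approx Y'$ if also $Y'\preceq Y$.

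\subsection{A random wave packet}
A \emph{cap} of level $\phi$ is a $K$-adic cube $\theta\subset[0,1)^n$ of side $K^{-\phi}$. We write $u_\theta$ for the part of $u$ with frequencies in $\theta$. Let $z=(x,t)\in X$, and let $0=\xi_0,\xi_1,\dots,\xi_J$ be the lower corners of nested caps of levels $0,\dots,J$. For integers $l,\tau$ put
$$t_\tau=\lfloor K^{-\tau}t\rfloor,\qquad y_{\phi,l}=\lfloor K^{-l}(x-t\xi_\phi)\rfloor,\qquad B(\phi,l,\tau)=(\xi_\phi,y_{\phi,l},t_\tau).$$
Thus $B(\phi,l,\tau)$ records a cap together with a box of width $K^l$ and duration $K^\tau$ that moves with velocity $\xi_\phi$. We shall often use the following change of frame.
\begin{equation}\label{frame}
\parbox{0.85\textwidth}{If $\phi'\geq\phi$ and $\tau\leq\phi+l$, then, once $\xi_{\phi'}$ and $t_\tau$ are known, $x-t\xi_\phi$ and $x-t\xi_{\phi'}$ differ by a known vector plus $O(K^l)$.}
\end{equation}

We call $T_l=B(l,l,2l)$ a \emph{tube} and $S_l=B(l,l+1,2l)$ a \emph{slab} of level $l$. Each slab consists of $K^n$ tubes. Let $T$ be a tube of level $l$ with cap $\theta$, corner $\xi$, position $y_T$ and initial time $t_T$. Its mass is
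$$M(T)=\int_{\R^n}|u_\theta(x,t_T)|^2\,\omega\big(K^{-l}(x-t_T\xi)-y_T\big)dx,\qquad\omega(x)=(1+|x|)^{-n-1}.$$
After rescaling, the propagator over the duration of $T$ acts on $u_\theta$ by a Schwartz kernel. So $M(T)$ changes by a bounded factor if $t_T$ is replaced by another time in $T$, or if $y_T$ is moved a bounded distance. Also $|u|^2\lesssim M(T)$ on a tube of level $0$. By Plancherel's theorem, the masses of the tubes of level $J$ with $t_T=0$ have sum $O(1)$.

Fix a slab $S$ of level $l$. We identify the $K^n$ subcaps $\theta'$ of its cap with the points of $\{0,\dots,K-1\}^n$. Let $M_S(\theta')$ be the mass of some tube with cap $\theta'$ that meets $S$, and put $M_S(G)=\sum_{\theta'\in G}M_S(\theta')$. Let $A_k=A^{n-k+1}$, where $A$ is a large dimensional constant. We write $P_V$ for the orthogonal projection onto $V$.

\begin{lem}\label{group}
For each slab $S$ whose cap has $u_\theta\neq0$, there are $O(\ln K)$ sets $G$ of subcaps, each with a subspace $V$ of some dimension $k$, and an assignment of a set $G(T)$ to each tube $T\subset S$, with the following properties.
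\begin{itemize}
\item[(i)] $G$ lies within distance $A_k$ of a translate of $V$. If $k\geq1$, at most half of $M_S(G)$ lies within distance $A_{k-1}$ of any affine $(k-1)$-plane.
\item[(ii)] Let $v(T)=\lfloor P_Vy_T\rfloor$, where $V$ belongs to $G(T)$. Then
$$\sum_v\max\{M(T):G(T)=G,\ v(T)=v\}\lesssim(\ln K)^2K^{k-n}M_S(G).$$
\end{itemize}
\end{lem}

\begin{proof}
Take the least $k$ for which the $A_k$-neighborhood of some affine $k$-plane carries at least the fraction $2^{k-n}$ of the mass. Let $G_1$ consist of the subcaps in that neighborhood. It satisfies (i) by the minimality of $k$. Remove $G_1$ and repeat. After $O(\ln K)$ steps the remaining set $G_*$ has $M_S(G_*)\leq K^{-n}M_S(G_1)$.

By Galilean invariance and scaling we may take $l=0$ and $S=[0,K)^n\times[0,1)$, and we work at time $0$. Put $u_G=\sum_{\theta'\in G}u_{\theta'}$ and $M_G(T)=\int|u_G|^2\omega(x-y_T)dx$. Assign to $T$ a set that maximizes $M_G(T)$, except that we assign $G_1$ if this set is $G_*$. Then $M(T)\lesssim(\ln K)^2\max_GM_G(T)$.

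The weight $\omega_K=\omega(\cdot/K)$ is comparable to a function with Fourier support in $\{|\xi|\leq1/K\}$. Hence $\int|u_G|^2\omega_K\lesssim M_S(G)$ for every set $G$ of subcaps. In particular, $\sum_TM_{G_*}(T)\lesssim K^{-n}M_S(G_1)$.

If $G$ is as in (i), the spectrum of $u_G$ lies in a box with $k$ sides $O(1)$ and $n-k$ sides $O(1/K)$. Therefore
$$|u_G|^2\lesssim|u_G|^2*\psi,\qquad\psi(x)=K^{k-n}(1+|P_Vx|+|x|/K)^{-10n}.$$
For tubes with distinct values of $v(T)$ we have $\sum_T\psi(x-y_T)\lesssim K^{k-n}\omega_K(x)$. Since $\omega_K*\omega\lesssim\omega_K$, these tubes satisfy $\sum_TM_G(T)\lesssim K^{k-n}M_S(G)$. This proves (ii).
\end{proof}

We now choose $z\in X$ at random, with probability proportional to $M(T_0)$. Suppose that $z$ and $\xi_l$ have been chosen. They determine $T_l$ and $S_l$, and hence $G_l=G(T_l)$, its subspace $V_l$, $k_l=\dim V_l$ and $v_l=v(T_l)$. We choose the next cap $\theta'\in G_l$ with probability $M_{S_l}(\theta')/M_{S_l}(G_l)$.

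The slab $S_l$ almost determines $G_l$. By \eqref{frame}, $(S_l,\xi_{l+1})$ and $(T_{l+1},t_{2l})$ almost determine each other. Since the choice of $\xi_{l+1}$ depends only on $(S_l,G_l)$, we obtain
\begin{equation}\label{markov}
\iota(Z|T_{l+1},t_{2l})\approx\iota(Z|S_l)
\end{equation}
whenever $Z$ is a function of $z$, $\xi_l$ and independent auxiliary randomness.

Define
$$g_l=\iota(t_{2l}|T_{l+1}),\qquad\lambda_l=n-k_l-\iota(T_l|S_l,G_l,v_l).$$
The first quantity measures how often the packet meets $X$, and the second measures the loss of mass. Lemma \ref{info} gives $0\leq g_l\preceq2$ and $\lambda_l\succeq0$. Also $g_l=0$ for $l\geq J/2$.

\begin{lem}\label{mass}
We have
$$\log\int_{X+[0,1]^{n+1}}|u|^2\leq\E\sum_{l<J}(g_l-\lambda_l)+o(J).$$
\end{lem}

\begin{proof}
Let $\Phi_l=H(T_l)+\E\log M(T_l)$. Then $\Phi_0=\log\sum_{z\in X}M(T_0)$, and $\Phi_J\leq\log C$ by Jensen's inequality. The chain rule gives
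$$H(T_l)=H(S_l,G_l)+H(v_l|S_l,G_l)+\E(n-k_l-\lambda_l).$$
By Jensen's inequality and Lemma \ref{group}(ii),
$$H(v_l|S_l,G_l)+\E\log M(T_l)\leq\E\big(k_l-n+\log M_{S_l}(G_l)\big)+o(1).$$
By the choice of the transition probabilities,
$$\E\log M_{S_l}(G_l)=H(\xi_{l+1}|S_l,G_l)+\E\log M(T_{l+1})+o(1).$$
Finally, $H(S_l,G_l,\xi_{l+1})=H(T_{l+1})+\E g_l+o(1)$. Hence $\Phi_l\leq\Phi_{l+1}+\E(g_l-\lambda_l)+o(1)$, and we sum over $l$.
\end{proof}

\subsection{The dimension at each scale}
The information in the position at scale $K^l$ is
$$F(\phi,l,\tau)=\iota\big(y_{\phi,l}\,\big|\,B(\phi,l+1,\tau)\big).$$
By Lemma \ref{info} and \eqref{frame},
\begin{equation}\label{mono}
F(\phi',l,\tau')\preceq F(\phi,l,\tau)\quad\text{if }\phi'\geq\phi\text{ and }\tau'\leq\min\{\tau,\phi+l\}.
\end{equation}
To compare a long thin box with a cube we must specify the time more precisely, and this lowers $F$. We keep track of the decrease in at most $m$ steps.

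Let $D=J/m$, and call $[jD,(j+1)D)$ the $j$th block. For $l$ in this block set
$$(\phi_i,\tau_i)=(iD,(i+j)D)\quad(0\leq i\leq j),\qquad(\phi_{j+1},\tau_{j+1})=(l,2l),$$
and define
$$\rho_i(l)=F(\phi_{i+1},l,\tau_{i+1})-F(\phi_{i+1},l,\tau_i),\qquad
d_l=F(0,l,\tau_0)+\sum_{i=0}^j\rho_i(l)+\lambda_l.$$
By \eqref{mono} we have $\rho_i(l)\succeq0$ and
\begin{equation}\label{chain}
d_l\succeq F(\phi_i,l,\tau_i)+\sum_{i'=i}^j\rho_{i'}(l)+\lambda_l,\qquad0\leq i\leq j+1.
\end{equation}
Taking $i=j+1$ gives
\begin{equation}\label{unc}
d_l\succeq\iota(T_l|S_l)+\lambda_l\succeq n-k_l.
\end{equation}
The hypothesis on $X$ enters only through the next lemma.

\begin{lem}\label{count}
For each multiple $l_0\leq J$ of $D$,
$$\sum_{l<l_0}(d_l+g_l-\lambda_l)\leq\log\gamma+\frac n2l_0,$$
up to an error whose $L^1$ norm is $o(J)$.
\end{lem}

\begin{proof}
All inequalities in this proof allow such errors. Write $l_0=j_0D$ and
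$$\Theta(i,j)=\iota\big(t_{(i+j-1)D}\,\big|\,B(iD,jD,(i+j)D)\big).$$
Then $\Theta(i,j)\leq D$ by Lemma \ref{info}. The chain rule gives
\begin{equation}\label{c1}
\sum_{l<l_0}F(0,l,\tau_0)=\iota\big(z|B(0,l_0,l_0)\big)-\sum_{j=1}^{j_0}\Theta(0,j).
\end{equation}
By the symmetry noted before Lemma \ref{info},
$$\rho_i(l)=\iota\big(t_{\tau_i}|B(\phi_{i+1},l+1,\tau_{i+1})\big)-\iota\big(t_{\tau_i}|B(\phi_{i+1},l,\tau_{i+1})\big).$$
For $i<j$ this telescopes over the $j$th block. With \eqref{frame} we get
\begin{equation}\label{c2}
\sum_{l\text{ in block }j}\rho_i(l)\leq\Theta(i,j+1)-\Theta(i+1,j).
\end{equation}
For $i=j$, \eqref{markov} gives $\rho_j(l)+g_l\approx\iota(t_{2jD}|T_{l+1})-\iota(t_{2jD}|T_l)$. Hence
\begin{equation}\label{c3}
\sum_{l\text{ in block }j}(\rho_j(l)+g_l)\leq\iota(t_{2jD}|T_{(j+1)D})\leq\Theta(j+1,j+1)+\Theta(j,j+1).
\end{equation}
Add \eqref{c2} and \eqref{c3}, for all $j<j_0$ and $i<j$, to \eqref{c1}. All the terms $\Theta$ cancel except $\Theta(i,j_0)$ with $1\leq i\leq j_0$, and these have sum at most $l_0$. Finally, $\iota(z|B(0,l_0,l_0))\leq\log\gamma+(\frac n2-1)l_0$ by Lemma \ref{info}.
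\end{proof}

\subsection{Reflection of scales}
Divide the subspaces of $\R^n$ into $O(1)$ classes so that $\|P_V-P_{V'}\|\leq1/10$ within each class. The \emph{color} of $l$ is the class of $V_l$. Let $\cA=\{\sigma:g_\sigma\geq\ep\}$, and define linked pairs from this random set as in Section \ref{sec2}.

\begin{prop}\label{refl}
There are random variables $\rho(\phi,l)$, $0\leq\phi<l<J$, such that the average of $\E|\rho(\phi,l)|$ is at most $C/m+o(1)$ and the following holds. On the event that $(\phi,l)$ is linked,
$$d_l+\rho(\phi,l)\succeq k_\phi.$$
On the event that $(\phi,l)$ is linked and $\phi,l$ have the same color,
$$d_l+\rho(\phi,l)\succeq n.$$
\end{prop}

We postpone the proof and first deduce \eqref{goal}. Let $\delta$ be given by Lemma \ref{disc}, and choose $m\geq1/\ep$ so large that $1/m$ is much smaller than $\ep^2\delta$. By \eqref{unc}, the proposition and Markov's inequality, the numbers $(d_l)_+$ satisfy the hypotheses of Lemma \ref{disc} with probability at least $1-\ep$.

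On this event take $l_0$ from that lemma and round it up to a multiple of $D$. Put $\mathcal G=\sum_{l<J}g_l$ and $\Lambda=\sum_{l<J}\lambda_l$. Up to errors whose $L^1$ norms are at most $(C\ep+o(1))J$, we have
$$\#\cA\geq\frac{\mathcal G}2,\qquad\sum_{l<l_0}d_l\geq\frac n2l_0+\frac n4\mathcal G,\qquad\sum_{l<l_0}g_l\geq\mathcal G,\qquad0\leq\sum_{l<l_0}\lambda_l\leq\Lambda.$$
There are only $m+1$ possible values of $l_0$, so Lemma \ref{count} applies to this random choice. With errors of the same size it yields
$$p_n(\mathcal G-\Lambda)\leq\Big(\frac n4+1\Big)\mathcal G-\Lambda\leq\log\gamma.$$
The complementary event contributes at most $(2\ep+o(1))J$ to $\E(\mathcal G-\Lambda)$. Since $\gamma\geq1$, Lemma \ref{mass} now gives \eqref{goal}.

\section{Proof of Proposition \ref{refl}}\label{sec5}

We may ignore the $O(LJ)$ pairs for which $\phi>J-2L$ or $l<\phi+3$.

\subsection{A plane spanned by actual directions}
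Fix $\phi$, write $k=k_\phi$, and put $b=\xi_{\phi+2L}-\xi_\phi$. Given $(z,\xi_\phi)$, call a subcap in $G_\phi$ \emph{popular} if it is chosen with probability at least $K^{-n}/4$. The popular subcaps carry more than half of the mass. By Lemma \ref{group}(i), the set of their projections to $V_\phi$ has width at least $A_{k-1}$ in every direction of $V_\phi$.

Choose $k+1$ popular subcaps whose projections $a_0,\dots,a_k$ span a simplex of maximal volume. By Cramer's rule, every popular projection has the form $a_0+\sum c_\nu(a_\nu-a_0)$ with $|c_\nu|\leq1$. So the matrix with columns $a_\nu-a_0$ has least singular value $\gtrsim A_{k-1}$.

Using independent auxiliary randomness, sample $b^\nu$ from the law of $b$ conditioned on $(z,\xi_\phi)$ and on the choice of the $\nu$th of these subcaps. Put $\bb=(b^0,\dots,b^k)$ and $U=\operatorname{span}\{b^\nu-b^0\}$. Then
$$K^{\phi+1}(b^\nu-b^0)=a_\nu-a_0+O(A_k).$$
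If $A$ is large, the matrix with these columns has least singular value at least $1$, and
$$\|P_U-P_{V_\phi}\|\leq1/10.$$
Note that $H(\bb)\lesssim L$. Also, given $(z,\xi_\phi)$, the law of each $b^\nu$ is at most $4K^n$ times the law of $b$.

We split the information in the position into its parts across and along $U$. With $\pi_{\phi'}=\lfloor P_{U^\perp}y_{\phi',l}\rfloor$, let
\begin{align*}
F^\perp(\phi',l,\tau)&=\iota\big(\pi_{\phi'}\,\big|\,B(\phi',l+1,\tau),\bb\big),\\
F^\parallel(\phi',l,\tau)&=\iota\big(y_{\phi',l}\,\big|\,\pi_{\phi'},B(\phi',l+1,\tau),\bb\big).
\end{align*}
Both are nonnegative, and both satisfy \eqref{mono} for the same reason as $F$.

\subsection{Almost invariance}

\begin{lem}\label{inv}
On the event that $(\phi,l)$ is linked, $F^\parallel(\phi,l,\phi+l)\succeq k_\phi$.
\end{lem}

\begin{proof}
We average over the triples $(\phi,l,\sigma)$ with $|\phi+l-2\sigma-4|\leq1$ and $0\leq\sigma<J/2$. Put $\tau=2\sigma+2$, so that $\phi+l-3\leq\tau\leq\phi+l-1$. Call a quantity \emph{negligible} if its average expectation tends to zero as $J\to\infty$ and then $L\to\infty$, with $K$ fixed. A negligible quantity stays negligible when it is multiplied by a fixed power of $K$.

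\smallskip
\noindent\textit{Step 1: two independence statements.}
For $h\in\R^n$ let
$$\widetilde B(\phi,\tau)=\big(\xi_\phi,\ \lfloor K^{-(\tau-\phi+L)}(x-t\xi_\phi+h)\rfloor,\ t_\tau\big),$$
and write $\widetilde B=\widetilde B(\phi,\tau)$. For fixed $\phi$ these partitions are nested in $\tau$. Since $H(b,\bb)\lesssim L$, the chain rule shows that the sum over $\tau$ of
\begin{equation}\label{i1}
I\big(b,\bb\,;\widetilde B(\phi,\tau-2L)\,\big|\,\widetilde B\big)
\end{equation}
is $O(L^2)$. So \eqref{i1} is negligible.

Next put $\bar t=K^{\tau-L}t_{\tau-L}$, which has at most $K^L$ values when $t_\tau$ is known. The box $\widetilde B(\phi+2L,\tau)$ determines $x-t\xi_\phi$ up to $O(K^{\tau-\phi})$. For a random shift $h$ it therefore determines $\widetilde B$, except with probability $O(K^{-L})$. We fix an $h$ for which this holds on average over $\phi$ and $\tau$. Then, on average,
\begin{equation}\label{i2}
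I\big(\bar t\,;\widetilde B(\phi+2L,\tau)\,\big|\,\widetilde B\big)\leq H(\bar t\,|\widetilde B(\phi,\tau))-H(\bar t\,|\widetilde B(\phi+2L,\tau))+O(LK^{-L}).
\end{equation}
For fixed $\tau$, the sum over $\phi$ of the difference is $O(L^2)$. So the left side of \eqref{i2} is negligible too.

\smallskip
\noindent\textit{Step 2: translations.}
Let $Y=K^{-l}(x-t\xi_\phi)$ and $Y'=K^{-l}(x-t\xi_{\phi+2L})$. Then
$$Y=Y'+K^{-l}\bar tb+O(K^{-L}).$$
The box $\widetilde B(\phi,\tau-2L)$ determines $\bar t$, and it determines $Y$ up to $O(K^{-L})$. The box $\widetilde B(\phi+2L,\tau)$ determines $b$, and it determines $Y'$ up to $O(K^{-L})$.

We condition on $\widetilde B$ throughout. Let $\mu_{\bar t}$ be the law of $Y$ given $\bar t$, let $\mu$ be its law given $(\bar t,\bb)$, and let $\mu'_b$ be the law of $Y'$ given $b$. Let $\dist$ be the distance between measures defined by testing against $1$-Lipschitz functions bounded by $1$. We write $\mu+v$ for the translate of $\mu$ by $v$.

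By \eqref{i1}, \eqref{i2} and Pinsker's inequality, the law of $Y$ given $(\bar t,b)$ is at negligible distance from both $\mu_{\bar t}$ and $\mu'_b+K^{-l}\bar tb$. Hence
$$\mathcal E(\bar t,b)=\dist(\mu_{\bar t},\ \mu'_b+K^{-l}\bar tb)$$
is negligible. By \eqref{i1}, so is $\dist(\mu,\mu_{\bar t})$.

Let $\bar t'$ be a copy of $\bar t$ that is independent of everything else given $\widetilde B$. By \eqref{i1} again, the laws of $(\bar t,b)$ and $(\bar t',b)$ are at negligible distance in total variation. Thus $\mathcal E(\bar t',b)$ is negligible. Replacing $b$ by $b^\nu$ costs at most a factor $4K^n$, so $\mathcal E(\bar t,b^\nu)$ and $\mathcal E(\bar t',b^\nu)$ are negligible. It follows that $\mu$ is at negligible distance from $\mu_{\bar t'}+K^{-l}(\bar t-\bar t')b^\nu$ for every $\nu$. Therefore
$$\eta=\sum_{\nu=1}^k\dist(\mu,\mu+v^\nu),\qquad v^\nu=K^{-l}(\bar t-\bar t')(b^\nu-b^0),$$
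is negligible.

\smallskip
\noindent\textit{Step 3: the two times are separated.}
Since $\phi\leq\sigma+1$, the tube $T_{\sigma+1}$ almost determines $\widetilde B$. Hence $\iota(t_{2\sigma}|\widetilde B)\succeq g_\sigma$. So if $\sigma\in\cA$, the actual value of $t_{2\sigma}$ has conditional probability at most $K^{-\ep/2}$, apart from an event of average probability $o(1)$. Given $\bar t'$, the inequality $|\bar t-\bar t'|<K^{2\sigma}$ allows at most three values of $t_{2\sigma}$. Thus, on average,
\begin{equation}\label{sep}
\mathbb P\big(\sigma\in\cA,\ |\bar t-\bar t'|<K^{2\sigma}\big)\leq3K^{-\ep/2}+o(1)=o(1).
\end{equation}

\smallskip
\noindent\textit{Step 4: information along $U$.}
Fix $\widetilde B,\bar t,\bar t',\bb$ with $|\bar t-\bar t'|\geq K^{2\sigma}$. The vectors $v^\nu$ span $U$ and have length $O(1/K)$. Their matrix has least singular value at least $K^{2\sigma-\phi-1-l}\geq K^{-6}$. So the lattice they generate contains a $1$-separated set $\mathcal Z$ of $\gtrsim K^k$ vectors of length at most $K$, each with coefficients at most $K^7$. In particular, $\dist(\mu,\mu+v)\leq K^7\eta$ for $v\in\mathcal Z$.

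Call the level sets of $(\pi_\phi,y_{\phi,l+1})$, as functions of $Y$, \emph{plates}. Fix $\kappa>0$, and let $\Omega$ be the union of the unit lattice cubes that carry more than the fraction $K^{\kappa-k}$ of the $\mu$-measure of their plate. Each plate contains at most $K^{k-\kappa}$ such cubes. The $1$-neighborhood of any translate of $\mathcal Z$ meets $O(1)$ plates. Therefore only a fraction $O(K^{-\kappa})$ of the points of that translate lie within distance $1$ of $\Omega$.

We test $\mu+v$ against $(1-\dist(\cdot,\Omega))_+$ and average over $v\in\mathcal Z$. This gives
$$\mu(\Omega)\lesssim K^{-\kappa}+K^7\eta.$$
For $Y\notin\Omega$ we have
$$\iota\big(y_{\phi,l}\,\big|\,\pi_\phi,y_{\phi,l+1},\widetilde B,\bar t,\bb\big)\geq k-\kappa.$$
The left side is $\preceq F^\parallel(\phi,l,\phi+l)$ by Lemma \ref{info}. Since $\kappa$ is arbitrary, the lemma follows from \eqref{sep}.
\end{proof}

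\subsection{Comparison of boxes}
Let $\phi$ and $l$ lie in the blocks $i$ and $j$, respectively. Define
$$\rho(\phi,l)=F(\phi,l,\phi+l)-F(\phi,l,\tau_i).$$
We first bound its average. We have $\rho(\phi,l)\succeq0$, $\E\rho(\phi,l)\leq n$ and $0\leq\phi+l-\tau_i<2D$. The chain rule gives
$$\E\rho(\phi,l)=\sum_{\tau=\tau_i}^{\phi+l-1}\Big(H\big(t_\tau|B(\phi,l+1,\tau+1)\big)-H\big(t_\tau|B(\phi,l,\tau+1)\big)\Big),$$
and every term is nonnegative. Fix $\tau<2J$ and $\phi\geq2D$. The values of $l$ that contribute lie in $[\tau+1-\phi,\tau+1-\phi+2D)$. By telescoping and \eqref{frame}, their total contribution is at most
$$h_\tau(\phi-2D)-h_\tau(\phi)+o(1),\qquad h_\tau(\phi)=H\big(t_\tau|B(\phi,\tau+1-\phi,\tau+1)\big)\in[0,1].$$
The sum of this over $\phi$ and $\tau$ is $O(DJ)+o(J^2)$. The pairs with $\phi<2D$ contribute $O(DJ)$. So the average of $\E|\rho(\phi,l)|$ is at most $C/m+o(1)$.

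Next we claim that
\begin{equation}\label{label}
I\big(y_{\phi',l}\,;\bb\,\big|\,B(\phi',l+1,\tau)\big)=o(1)
\end{equation}
on average, when $(\phi',\tau)$ is any of $(\phi_{i'},\tau_{i'})$, $(\phi_{i'+1},\tau_{i'})$, $(\phi,\tau_i)$ or $(\phi,\phi+l)$. The left side equals
$$H(\bb|B(\phi',l+1,\tau))-H(\bb|B(\phi',l,\tau)).$$
Fix $\phi$ and sum over $l>\phi$ in one block. If $\phi'$ does not depend on $l$, the boxes are nested and the sum is at most $H(\bb)\lesssim L$. If $\phi'=l$, then \eqref{markov} shows that $H(\bb|S_l)\leq H(\bb|T_{l+1})+o(1)$, and likewise with $t_{2jD}$ added to both conditions. So the sum again telescopes, now with an error $o(D)$. This proves \eqref{label}.

By Lemma \ref{info}, $F\approx F^\parallel+F^\perp$ at all these arguments. Each of the two parts decreases when the time is specified more precisely. So the decrease in either part is $\preceq$ the decrease in $F$. With \eqref{mono}, this gives
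\begin{align*}
F^\parallel(\phi_i,l,\tau_i)+\rho(\phi,l)&\succeq F^\parallel(\phi,l,\phi+l),\\
F^\perp(\phi_i,l,\tau_i)+\sum_{i'=i}^j\rho_{i'}(l)&\succeq F^\perp(l,l,2l).
\end{align*}
We insert these in \eqref{chain} and obtain
$$d_l+\rho(\phi,l)\succeq F^\parallel(\phi,l,\phi+l)+F^\perp(l,l,2l)+\lambda_l.$$
Since $F^\perp\geq0$ and $\lambda_l\succeq0$, Lemma \ref{inv} gives the first assertion of the proposition.

If $\phi$ and $l$ have the same color, then $k_\phi=k_l$ and $\|P_U-P_{V_l}\|\leq1/5$. The latter event is determined by $(S_l,G_l,\bb)$. On it, the map $y\mapsto(P_{U^\perp}y,P_{V_l}y)$ is bi-Lipschitz with absolute constants, so $\pi_l$ and $v_l$ almost determine $T_l$. Hence, on this event,
$$F^\perp(l,l,2l)\succeq\iota(\pi_l|S_l,G_l,v_l,\bb)\approx\iota(T_l|S_l,G_l,v_l,\bb)\approx n-k_l-\lambda_l.$$
In the last step we used \eqref{label} with $(\phi',\tau)=(l,2l)$, and the fact that $G_l$ and $v_l$ are functions of $T_l$. Together with Lemma \ref{inv}, this gives the second assertion.

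\section{Applications to well-posedness}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm4}]
The main point is the uniform resolvent estimate
\begin{equation}\label{res}
\|w^{1/2}(-\Delta-\zeta)^{-1}w^{1/2}\|_{L^2\to L^2}\leq C\|w\|_{\LL^{\alpha,p}},\qquad\zeta\in\mathbb C\setminus[0,\infty).
\end{equation}
To prove it, normalize $\|w\|_{\LL^{\alpha,p}}=1$. Let $\sigma_\rho$ be the surface measure on the sphere of radius $\rho\geq1$. By Plancherel's theorem in $t$, Theorem \ref{thm2} gives
$$\|\widehat{g\,d\sigma_\rho}\|_{L^2(W)}^2\lesssim\rho^{1+2s}\|W\|_{\LL^{2s+2,p_n}}\|g\|_{L^2(\sigma_\rho)}^2$$
for all small $s>0$. Choose $q>1$ with $qp_n\leq p$ and $q\alpha\leq2$, and let $W=w\chi_{\{w>\rho^{1/2}\}}$. Then $W\leq\rho^{-(q-1)/2}w^q$. Since $w$ is supported in the unit ball and $2p_n<n$, we have $\|W\|_{\LL^{2s+2,p_n}}\lesssim\rho^{-(q-1)/2}$ for small $s$. For $w-W\leq\rho^{1/2}$ we use the trace inequality $\int_{|x|\leq1}|\widehat{g\,d\sigma_\rho}|^2\lesssim\|g\|_{L^2(\sigma_\rho)}^2$. Altogether there is $c>0$ such that
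\begin{equation}\label{gain}
\|\widehat{g\,d\sigma_\rho}\|_{L^2(w)}^2\lesssim\rho^{1-c}\|g\|_{L^2(\sigma_\rho)}^2.
\end{equation}

We also have $\|w\|_{\LL^{2,p_n}}\lesssim1$. So, by the Fefferman-Phong inequality \cite{F}, any kernel that is $O(|x|^{2-n})$ for $|x|\leq2$ makes a bounded contribution to \eqref{res}. This covers the case in which $\lambda=|\zeta|^{1/2}$ is bounded. For large $\lambda$ it covers the part of the resolvent outside a smooth cutoff $\chi(|\xi|/\lambda)$ to $|\xi|\sim\lambda$.

We test the remaining part against $f_1,f_2$ of norm one in $L^2(w^{-1})$. The result is a constant times
$$\int\frac{\chi(\rho/\lambda)h(\rho)}{\rho^2-\zeta}d\rho,\qquad h(\rho)=\int\widehat{f_1}\,\overline{\widehat{f_2}}\,d\sigma_\rho.$$
Here $|h|\lesssim\lambda^{1-c}$ by the dual of \eqref{gain}. Also $|h'|\lesssim\lambda^n$, because $f_1$ and $f_2$ are supported in the unit ball and bounded in $L^1$. The Cauchy integral is therefore $O(\lambda^{-c}\ln\lambda)$. This proves \eqref{res}.

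By Kato's theory of smooth operators \cite{K}, \eqref{res} implies
\begin{gather*}
\|e^{it\Delta}f\|_{L^2(w)}\lesssim\|w\|_{\LL^{\alpha,p}}^{1/2}\|f\|_2,\\
\Big\|\int_0^te^{i(t-t')\Delta}F(\cdot,t')dt'\Big\|_{L^2(w)}\lesssim\|w\|_{\LL^{\alpha,p}}\|F\|_{L^2(w^{-1})}.
\end{gather*}
Since $\|Vu\|_{L^2(w^{-1})}\leq\|u\|_{L^2(w)}$, the Duhamel map for \eqref{cp} is a contraction on $L^2(w)$ when the norm of $w$ is small. The dual of the first estimate shows that the solution belongs to $C_tL_x^2$ and satisfies the stated bound.
\end{proof}

\section{Appendix}\label{sec7}

\subsection{Proof of Proposition \ref{prop0}}
Let $\alpha=2s+2$, let $N$ be large, and put $R=N^{n/(\alpha p)}$. The hypothesis says that $R/N^2\to\infty$. By pigeonholing, some sphere centered at the origin with radius $\rho\in[N,2N]$ contains a set $\Sigma$ of $\gtrsim N^{n-2}$ integer points.

For a small constant $c$, let $\widehat f$ be the characteristic function of the $c/R$-neighborhood $\Omega$ of $\Sigma/\rho$. Let $w$ be the characteristic function of the $c$-neighborhood of $2\pi\rho\Z^n\cap\{|x|\leq R\}$. Then
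$$\|w\|_{\LL^{\alpha,p}}\lesssim\max\{1,R^\alpha N^{-n/p}\}=1.$$
On the support of $w$, and for $|t|\leq R$ and $\xi\in\Omega$, the phase $x\cdot\xi-t|\xi|^2$ equals $-t+O(c)$ modulo $2\pi$. Hence $|e^{it\Delta}f|\gtrsim|\Omega|$ there, while $\|f\|_{\dot H^s}^2\sim|\Omega|$. So \eqref{indep} would give
$$1\gtrsim|\Omega|\,R\,(R/N)^n\gtrsim R/N^2,$$
which is impossible for large $N$.

\end{document}
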